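\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\pts}{\mathcal P}
\newcommand{\vrts}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\parag}[1]{\medskip\noindent{\bf #1} }

\title{Curved hypersurfaces have more incidences than hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $n$ points and $n$ paraboloids in $\RR^d$ with no $K_{s,s}$ in the incidence graph, for a constant $s$, and with $n^{2-(2+o(1))/d}$ incidences, where $o(1)$ refers to $d\to\infty$.
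The best previous lower bound for hypersurfaces of any bounded degree was $n^{2-(4+o(1))/d}$, and it came from hyperplanes.
The construction raises the known exponent in every dimension $d\ge 3$. In $\RR^3$ it raises it from $7/5$ to $13/9-\eps$.
With translates of a single cubic hypersurface we obtain $n^{2-(3+o(1))/d}$ incidences, a new lower bound for Zarankiewicz's problem for real algebraic graphs.

We also prove that hyperplanes cannot do as well. With no $K_{s,s}$ they have at most $n^{2-(\gamma-o(1))/d}$ incidences, where $\gamma=3.146\ldots$ solves $\gamma-\ln\gamma=2$. The classical upper bound has $2$ in place of $\gamma$.

The lower bounds come from thinning integer grids so that they avoid low-dimensional varieties. The upper bound applies the partition theorem inside flats of decreasing dimension.
\end{abstract}

\section{Introduction}

Let $\pts$ be a finite set of points and let $\vrts$ be a finite set of hypersurfaces in $\RR^d$.
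We write $I(\pts,\vrts)$ for the number of \emph{incidences}, that is, of pairs $(p,V)\in\pts\times\vrts$ with $p\in V$.
These pairs are the edges of the bipartite \emph{incidence graph}.
For $n$ points and $n$ lines in the plane, Szemer\'edi and Trotter \cite{ST83} proved the tight bound $O(n^{4/3})$.
When $d\ge 3$, all the hypersurfaces may share a curve that contains all the points.
One therefore forbids a complete bipartite subgraph $K_{s,s}$, where $s$ is a constant, and asks how many incidences can remain.
The following theorem collects the standard upper bounds.
Throughout the paper, implicit constants may depend on the dimension, the degree, $s$, $\eps$, and other fixed parameters.

\begin{theorem}\label{th:Upper}
Consider $n$ points and $n$ hypersurfaces of bounded degree in $\RR^d$, with no $K_{s,s}$ in the incidence graph.\\
(a) (Chazelle \cite{Ch93}; Brass and Knauer \cite{BK03}; Apfelbaum and Sharir \cite{AS07}) For hyperplanes, the number of incidences is $O\left(n^{2-2/(d+1)}\right)$.\\
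(b) (Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ}; see also Tidor and Yu \cite{TY24}) For hypersurfaces from a fixed algebraic family with $r$ parameters, and for any $\eps>0$, the number of incidences is
\[ O\left(n^{2-(d+r-2)/(dr-1)+\eps}\right). \]
\end{theorem}

The exponent in part (b) is $2-2/(d+1)+\eps$ when $r=d$, and it approaches $2-1/d$ as $r$ grows.
Over finite fields the exponent $2-1/d$ is attained \cite{MST24b}.

Over the reals, lower bounds have come from hyperplanes.
Brass and Knauer \cite{BK03} obtained the first ones from random subsets of grids.
Sheffer \cite{Sh16} derived new bounds for unequal numbers of points and hypersurfaces, and showed that the upper bound for graphs with no $K_{2,t}$ is nearly tight.
His bounds hold also for spheres, paraboloids, and hypersurfaces of any degree.
However, these configurations are images of a point-hyperplane configuration under a change of variables, so they have the same incidence graph.
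For $n$ points and $n$ hypersurfaces of any bounded degree, the best lower bound that we know of is the following.

\begin{theorem}\label{th:ST} {\bf (Sudakov and Tomon \cite{SuTo}, refining Balko, Cibulka, and Valtr \cite{BCV})}
For every $d\ge 3$ there is an $s$ such that, for every $n$, some $n$ points and $n$ hyperplanes in $\RR^d$ have no $K_{s,s}$ and $\Omega(n^{2-\eta_d})$ incidences. Here
\[ \eta_d=\frac{2(2d+3)}{(d+2)(d+3)} \ \text{ for odd } d, \qquad \eta_d=\frac{2(2d^2+d-2)}{(d+2)(d^2+2d-2)} \ \text{ for even } d. \]
\end{theorem}

Thus the extremal exponent for hypersurfaces was known to lie between $2-(4+o(1))/d$ and $2-1/d$.
We show that curvature can be exploited, and replace the $4$ with $2$.

\begin{theorem}\label{th:Parab}
Consider $\eps>0$ and integers $d\ge 3$ and $1\le k\le d/2$, and set
\[ \mu_{d,k}=1+\frac{k(k+3)(d-k)}{2(k^2+k+d)}. \]
There is an $s$ such that, for every $n$, some $n$ points and $n$ elliptic paraboloids in $\RR^d$ have no $K_{s,s}$ in the incidence graph and
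$\Omega\left(n^{2-1/\mu_{d,k}-\eps}\right)$
incidences.
For large $d$ and $k=\lceil d^{2/3}\rceil$ we have $\mu_{d,k}>d/2-d^{2/3}$, so the exponent can be taken to be $2-2/d-O(d^{-4/3})$.
\end{theorem}

\parag{Remarks.} (a) Theorem \ref{th:Parab} improves the exponent of Theorem \ref{th:ST} for every $d\ge 3$, since $\mu_{d,\lfloor d/2\rfloor}\ge d/4+1>1/\eta_d$. Here are some values, with the $\eps$ omitted.
\begin{center}
\begin{tabular}{l|cccccc}
$d$ & 3 & 4 & 5 & 6 & 10 & 20\\ \hline
Theorem \ref{th:ST} & 1.400 & 1.485 & 1.536 & 1.587 & 1.706 & 1.830\\
Theorem \ref{th:Parab} & 1.444 & 1.500 & 1.577 & 1.625 & 1.741 & 1.859\\
value of $k$ & 1 & 2 & 2 & 2 & 3 & 6
\end{tabular}
\end{center}
(b) In $\RR^3$ the exponent is $13/9-\eps$, and the incidence graph can be taken to contain no $K_{3,t}$, for a constant $t$. That is, any three points lie on fewer than $t$ of the paraboloids. Under this restriction the upper bound of \cite{FPSSZ} is $O(n^{3/2+\eps})$; see also \cite{KMSS,Zahl}.
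\medskip

We deduce Theorem \ref{th:Parab} from a bound that covers all degrees and all numbers of points and hypersurfaces.
The \emph{graph} of a polynomial $f$ in $d-1$ variables is the hypersurface $x_d=f(x_1,\ldots,x_{d-1})$.

\begin{theorem}\label{th:General}
Consider integers $D\ge 1$ and $1\le k\le d-1$, and real numbers $0<w\le 1/D$ and $\eps>0$. Set
\[ \mu=1+(d-k)w \qquad\text{and}\qquad \nu=\sum_{i=0}^{D}\binom{k+i-1}{i}(1-iw). \]
There is an $s$ such that, for all $m$ and $n$, there exist a set $\pts$ of $m$ points and a set $\vrts$ of $n$ graphs of polynomials of degree at most $D$ in $\RR^d$, with no $K_{s,s}$ in the incidence graph and with
\[ I(\pts,\vrts)=\Omega\left(\min\left\{m^{1-1/\mu-\eps}n,\ mn^{1-1/\nu-\eps}\right\}\right). \]
\end{theorem}

When $d=2$ this is, up to the $\eps$, the construction of Elekes \cite{Elekes}.
When $D=1$ and $m=n$, the best choice of $k$ and $w$ gives $\mu=\nu=1+\lfloor d^2/4\rfloor/d$, so the exponent is again $2-(4+o(1))/d$.
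The gain in Theorem \ref{th:Parab} is due to the quadratic terms.

Paraboloids depend on about $d^2/2$ parameters.
The case $r=d$ of Theorem \ref{th:Upper}(b) has received special attention, since it is an instance of Zarankiewicz's problem for algebraic graphs in $\RR^d\times\RR^d$; see \cite{FPSSZ,MST24b,TY24}.
We improve the lower bound in this case too.

\begin{theorem}\label{th:Cubic}
For every $d\ge 13$ there exist a cubic form $\Phi$ in $d$ variables and an $s$ with the following property.
For every $n$, some $n$ points and $n$ translates of the hypersurface $\{\Phi=1\}\subset\RR^d$ have no $K_{s,s}$ in the incidence graph and
$\Omega\left(n^{2-3/(d-\sqrt{12d})}\right)$
incidences.
\end{theorem}

The exponents in Theorems \ref{th:Parab} and \ref{th:Cubic} are below the one in Theorem \ref{th:Upper}(a), so a better choice of hyperplanes might still match them.
Our last main result rules this out in high dimension.

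\begin{theorem}\label{th:Hyper}
Let $\gamma=3.146\ldots$ be the solution of $\gamma-\ln\gamma=2$ with $\gamma>1$, and set $N=d/\gamma+2\sqrt d+3$.
Any $n$ points and $n$ hyperplanes in $\RR^d$ with no $K_{s,s}$ in the incidence graph have $O\left(n^{2-1/N}\right)$ incidences.
\end{theorem}

This is stronger than Theorem \ref{th:Upper}(a) for $d\ge 150$, and it changes the leading constant from $2$ to $\gamma$.
For the history of that bound, see \cite{MST24a}.
The usual lifting turns spheres in $\RR^d$ into hyperplanes in $\RR^{d+1}$, so Theorem \ref{th:Hyper} applies to spheres with $d+1$ in place of $d$.
Since $\gamma>3$, we obtain the following separation.

\begin{corollary}
For all sufficiently large $d$, the configurations of Theorem \ref{th:Cubic} and of Theorem \ref{th:Parab} (with $k=\lceil d^{2/3}\rceil$ and small $\eps$) have more incidences, by a power of $n$, than any $n$ points and $n$ hyperplanes or spheres in $\RR^d$ with no $K_{t,t}$, for any fixed $t$.
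\end{corollary}

Our constructions combine the grids of Elekes \cite{Elekes} with random thinning, as used by Brass and Knauer \cite{BK03} and Sheffer \cite{Sh16}.
We control complete bipartite subgraphs through the dimensions of the varieties that they lie on, in the spirit of algebraic constructions for Tur\'an problems \cite{BBK}.
The points are thinned to avoid varieties of dimension below $k$, and the hypersurfaces are thinned so that few of them share a variety of dimension $k$ or more.
For hyperplanes the two losses balance at $k\approx d/2$.
A quadratic polynomial has about $k^2/2$ independent coefficients on a $k$-dimensional variety.
Letting each coefficient vary over a short range then allows $k=o(d)$, and almost nothing is lost in the first thinning.
The proof of Theorem \ref{th:Hyper} passes to smaller and smaller flats, as in \cite{AS07,MST24a}.
Its new ingredient is a fresh partition of all the hyperplanes inside each flat, which becomes more effective as the dimension drops.

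Section \ref{sec:grids} contains the tools concerning varieties and grids, and Section \ref{sec:cubic} studies sums of varieties inside a cubic hypersurface.
We prove the lower bounds in Section \ref{sec:lower} and Theorem \ref{th:Hyper} in Section \ref{sec:upper}.

We do not determine the extremal exponents.
Write the exponent as $2-c/d$ and let $d\to\infty$.
Then $c$ lies in $[1,2]$ for hypersurfaces of bounded degree, in $[2,3]$ for families with $d$ parameters, and in $[\gamma,4]$ for hyperplanes.
We expect that $c=2$ in the first case.
As evidence, Section \ref{sec:limits} shows that no grid construction of our type gives a smaller value.
That section also shows that curvature gives no advantage when $K_{2,2}$ is forbidden.

\section{Varieties and grids}\label{sec:grids}

Varieties and their dimensions are taken over $\CC$, and $[K]=\{1,\ldots,K\}$.
We use B\'ezout's inequality in the following form (see for example \cite{Heintz}).

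\begin{theorem}\label{th:Bezout}
(a) If $V\subseteq\CC^e$ is the common zero set of any family of polynomials of degree at most $D$, then the degrees of the irreducible components of $V$ sum to at most $D^e$.\\
(b) If $Z$ is an irreducible variety and $H$ is a hyperplane that does not contain $Z$, then the components of $Z\cap H$ have dimension $\dim Z-1$, and their degrees sum to at most $\deg Z$.
\end{theorem}

The first consequence is the standard fact that a variety of low dimension contains few grid points.

\begin{lemma}\label{le:grid}
An irreducible variety $Z\subseteq\CC^e$ contains at most $\deg Z\cdot K^{\dim Z}$ points of $[K]^e$.
\end{lemma}
\begin{proof}
We use induction on $\dim Z$, the case of a point being clear.
If $\dim Z\ge 1$, some coordinate $x_i$ is not constant on $Z$.
Intersect $Z$ with the $K$ hyperplanes $x_i=1,\ldots,x_i=K$, and apply Theorem \ref{th:Bezout}(b) and the induction hypothesis.
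\end{proof}

On a variety of high dimension, in contrast, few polynomials can agree.
Given positive integers $B_0,\ldots,B_D$, let
\begin{equation}\label{eq:family}
\cF=\Big\{\sum_{|\alpha|\le D}c_\alpha x^\alpha \ :\ c_\alpha\in[B_{|\alpha|}]\Big\}\subset\ZZ[x_1,\ldots,x_e],
\qquad B=\prod_{i=0}^D B_i^{\binom{k+i-1}{i}}.
\end{equation}

\begin{lemma}\label{le:agree}
Let $Z\subseteq\CC^e$ be an irreducible variety of dimension at least $k$, and let $f_0\in\cF$.
Then at most $|\cF|/B$ polynomials of $\cF$ are equal to $f_0$ on $Z$.
\end{lemma}
\begin{proof}
The coordinates generate the function field of $Z$, so some $k$ of them are algebraically independent on $Z$.
By symmetry we may assume that these are $x_1,\ldots,x_k$.
Suppose that $f,f'\in\cF$ both equal $f_0$ on $Z$, and have the same coefficient at every monomial that involves one of $x_{k+1},\ldots,x_e$.
Then $f-f'$ is a polynomial in $x_1,\ldots,x_k$ that vanishes on $Z$, so $f=f'$.
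There are $\binom{k+i-1}{i}$ monomials of degree $i$ in $x_1,\ldots,x_k$.
Hence the coefficients of all the other monomials can be chosen in exactly $|\cF|/B$ ways.
\end{proof}

We thin both the points and the hypersurfaces with the following lemma.

\begin{lemma}\label{le:thin}
Consider $a,\eps>0$, $h\ge 1$, and $L\ge 2$, and set $s_0=\lceil (a+1)/\eps\rceil$.
Let $A$ be a finite set, and let $\mathcal C$ be a family of at most $L^a$ subsets of $A$, each of size at most $h$.
Then some subset of $A$ of size $\lfloor |A|/(hL^\eps)\rfloor$ has fewer than $s_0$ elements in each member of $\mathcal C$.
\end{lemma}
\begin{proof}
Choose a subset of this size uniformly at random.
It contains $s_0$ prescribed elements with probability at most $(hL^\eps)^{-s_0}$.
The probability of failure is therefore at most $L^a h^{s_0}(hL^\eps)^{-s_0}\le 1/L<1$.
\end{proof}

The \emph{density} of a configuration is $I(\pts,\vrts)/(|\pts||\vrts|)$.
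Passing to uniformly random subsets of prescribed sizes preserves the expected density and creates no $K_{s,s}$.
It thus suffices to construct configurations of a given density with \emph{at least} $m$ points and \emph{at least} $n$ hypersurfaces.

\section{Sums of varieties in a cubic hypersurface}\label{sec:cubic}

In this section $d\ge 13$ and $k=\lceil\sqrt{12d}\rceil\le d$.
Given a cubic form $\Phi$, let $\tau$ be the symmetric trilinear form with $\Phi(x)=\tau(x,x,x)$.

\begin{lemma}\label{le:generic}
There is a nonsingular cubic form $\Phi$ in $d$ variables, with positive integer coefficients, such that $\tau$ does not vanish on $U\times U\times W$ for any $k$-dimensional subspaces $U,W\subseteq\CC^d$.
\end{lemma}
\begin{proof}
Regard $\CC^d$ as the space of linear forms in $d$ variables, so that $\tau$ is a linear functional on the space of cubic forms in these variables.
For fixed $U$ and $W$, vanishing on $U\times U\times W$ means annihilating all the products $uu'w$ with $u,u'\in U$ and $w\in W$.
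Fix a monomial order.
Choose a basis $u_1,\ldots,u_k$ of $U$ with distinct leading variables, and likewise a basis $w_1,\ldots,w_k$ of $W$.
There are $k^2(k+1)/2$ products $u_iu_jw_l$ with $i\le j$.
At most three of them share a leading monomial, since that monomial and the leading variable of $w_l$ determine $i,j,l$.
So these products span a space of dimension at least $k^2(k+1)/6$, and $\tau$ must satisfy that many independent linear conditions.

The pairs $(U,W)$ form a projective variety of dimension $2k(d-k)$, and $k^2(k+1)/6>2kd$ because $k^2\ge 12d$.
Hence the forms that fail for some pair $(U,W)$ lie in a proper subvariety of the space of all cubic forms.
The same is true of the singular forms.
The forms with positive integer coefficients are Zariski dense, so one of them avoids both subvarieties.
\end{proof}

We fix such a form $\Phi$ from now on.

\begin{lemma}\label{le:sums}
Let $A,A'\subseteq\CC^d$ be irreducible varieties such that $\Phi(x+y)$ is constant for $x\in A$ and $y\in A'$.
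Then $\min\{\dim A,\dim A'\}<k$.
\end{lemma}
\begin{proof}
Consider the $2d$-dimensional space of pairs $(\lambda,w)$, where $\lambda$ is a linear functional on $\CC^d$ and $w\in\CC^d$.
It carries the nondegenerate bilinear form $\langle(\lambda,w),(\lambda',w')\rangle=\lambda(w')+\lambda'(w)$.
Set
\[ \psi(x)=(\tau(x,x,\cdot),x), \qquad h_{\lambda,w}(x)=\langle(\lambda,w),\psi(x)\rangle=\lambda(x)+\tau(x,x,w). \]
Let $E$ be the subspace of pairs $(\lambda,w)$ for which $h_{\lambda,w}$ is constant on $A$, and define $E'$ in the same way for $A'$.
We have
\[ \Phi(x+y)=\Phi(x)+3\langle\psi(x),\psi(y)\rangle+\Phi(y). \]
It follows that $\psi(y)-\psi(y')\in E$ for all $y,y'\in A'$.
By definition, $E'$ is the orthogonal complement of the span of these differences.
Thus $\dim E+\dim E'\ge 2d$, and by symmetry we may assume that $\dim E\ge d$.

Let $j=\dim A$, let $a$ be a smooth point of $A$, and let $U$ be the $j$-dimensional tangent space at $a$.
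For $(\lambda,w)\in E$, the differential of $h_{\lambda,w}$ at $a$ is $\lambda+2\tau(a,\cdot,w)$, and it vanishes on $U$.
The functionals that vanish on $U$ form a space of dimension $d-j$.
So the subspace $E_0\subseteq E$ on which this differential is zero has dimension at least $j$.
On $E_0$ the vector $w$ determines $\lambda$.
Hence the vectors $w$ that occur in $E_0$ form a subspace $W$ of dimension at least $j$.

For $(\lambda,w)\in E_0$, Taylor's formula gives
\[ \tau(x-a,x-a,w)=h_{\lambda,w}(x)-h_{\lambda,w}(a)=0 \qquad\text{for all } x\in A. \]
Given $u\in U$, substitute an analytic arc $x(t)=a+tu+O(t^2)$ in $A$, divide by $t^2$, and let $t\to 0$.
This gives $\tau(u,u,w)=0$.
By polarization $\tau$ vanishes on $U\times U\times W$, so $j<k$ by Lemma \ref{le:generic}.
\end{proof}

\section{Proofs of the lower bounds}\label{sec:lower}

We first prove Theorem \ref{th:General} and deduce Theorem \ref{th:Parab} from it.
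We then prove Theorem \ref{th:Cubic}.

\subsection{Proving Theorem \ref{th:General}}\label{ssec:general}

We may assume that $\eps<w$.
Set $e=d-1$, and let $r=\binom{e+D}{D}$ be the number of monomials of degree at most $D$ in $e$ variables.
For a large integer $L$, set
\[ K=\lfloor L^w\rfloor \qquad\text{and}\qquad B_i=\lfloor L/K^i\rfloor \quad (0\le i\le D). \]
Since $w\le 1/D$, we have $B_i\ge 1$ and $B_i=\Theta(L^{1-iw})$.
Let $\cF$ and $B$ be as in \eqref{eq:family}.
Then $|\cF|\le L^r$ and $B=\Theta(L^\nu)$.
Each monomial contributes at most $L$ to the value of a polynomial of $\cF$ on $[K]^e$, so
\begin{equation}\label{eq:values}
f(x)\in[rL] \qquad\text{for all } f\in\cF \text{ and } x\in[K]^e.
\end{equation}

For a nonempty set $\cG\subseteq\cF$, let $V(\cG)\subseteq\CC^e$ be the variety on which all the polynomials of $\cG$ agree.
It depends only on the affine span of $\cG$, which is spanned by at most $r+1$ members of $\cG$.
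Let $\cZ$ be the set of irreducible components of all the varieties $V(\cG)$.
By Theorem \ref{th:Bezout}(a), we have $|\cZ|\le D^eL^{r(r+1)}$, and each member of $\cZ$ has degree at most $D^e$.
We apply Lemma \ref{le:thin} twice, with $a=(r+1)^2$.

\begin{itemize}
\item Take $A=[K]^e$ and the sets $Z\cap[K]^e$, where $Z\in\cZ$ and $\dim Z<k$.
By Lemma \ref{le:grid} we may take $h=D^eK^{k-1}$.
We obtain a set $X\subseteq[K]^e$ of size $\Theta(L^{(d-k)w-\eps})$ with fewer than $s_0$ points on each such $Z$.
\item Take $A=\cF$ and the sets $\{f\in\cF: f=f_0\text{ on }Z\}$, where $f_0\in\cF$, $Z\in\cZ$, and $\dim Z\ge k$.
By Lemma \ref{le:agree} we may take $h=|\cF|/B$.
We obtain a set $\cF'\subseteq\cF$ of size $\Theta(L^{\nu-\eps})$ in which no $s_0$ polynomials agree on such a $Z$.
\end{itemize}

Let $\pts=X\times[rL]$, and let $\vrts$ be the set of graphs of the polynomials in $\cF'$.
Then $|\pts|=\Theta(L^{\mu-\eps})$ and $|\vrts|=\Theta(L^{\nu-\eps})$.
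By \eqref{eq:values}, every graph contains exactly one point of $\pts$ above each $x\in X$.
The density is therefore $1/(rL)$.

We claim that there is no $K_{s,s}$ for $s=D^es_0$.
Suppose that $s$ points of $\pts$ lie on the graphs of all the polynomials in a set $\cG\subseteq\cF'$ of size $s$.
These points project to $s$ distinct points of $X\cap V(\cG)$.
Since $V(\cG)$ has at most $D^e$ components, one component $Z$ contains at least $s_0$ points of $X$.
By the choice of $X$ we have $\dim Z\ge k$.
But the $s\ge s_0$ polynomials of $\cG$ agree on $Z$, contrary to the choice of $\cF'$.

Finally, given $m$ and $n$, take $L=\lceil C\max\{m^{1/(\mu-\eps)},n^{1/(\nu-\eps)}\}\rceil$ for a large constant $C$.
Then $|\pts|\ge m$ and $|\vrts|\ge n$.
Passing to subsets gives $m$ points and $n$ graphs with at least $mn/(rL)$ incidences.
Since $\eps$ can be taken arbitrarily small, this proves Theorem \ref{th:General}. \qed

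\subsection{Using Theorem \ref{th:General}}

To prove Theorem \ref{th:Parab}, take $D=2$ and
\[ w=\frac{k(k+3)}{2(k^2+k+d)}. \]
The condition $w\le 1/2$ is equivalent to $k\le d/2$.
We have $\nu=1+k(k+3)/2-(k^2+2k)w$, and our choice of $w$ gives $\nu=\mu=\mu_{d,k}$.
So for $m=n$, Theorem \ref{th:General} provides $\Omega(n^{2-1/\mu_{d,k}-\eps})$ incidences with graphs of polynomials of degree at most two.
Now apply the bijection
\[ (x_1,\ldots,x_d)\mapsto\left(x_1,\ldots,x_{d-1},\ x_d+C(x_1^2+\cdots+x_{d-1}^2)\right), \]
a device that \cite{Sh16} attributes to Solymosi.
It preserves the incidence graph, and for large $C$ it turns all the graphs into elliptic paraboloids.

For large $d$, the integer $k=\lceil d^{2/3}\rceil$ is at most $d/2$, and
\[ \mu_{d,k}\ge 1+\frac{d-k}{2}\cdot\frac{k^2}{k^2+d}\ge 1+\frac12\left(d-k-\frac{d^2}{k^2}\right)>\frac d2-d^{2/3}. \]
This completes the proof of Theorem \ref{th:Parab}. \qed

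\parag{Three points in $\RR^3$.}
We now justify Remark (b), where $d=3$, $D=2$, $k=1$, and $B=B_0B_1B_2$.
Consider three distinct points of $[K]^2$.
If they are not collinear, then no nontrivial combination of $1,x_1,x_2$ vanishes at all three.
If they are collinear, then the same holds for $1,x_i,x_i^2$, for some $i$.
In either case, the values of $f\in\cF$ at the three points and the other three coefficients of $f$ determine $f$.
Since $B_1\ge B_2$, at most $|\cF|/B$ polynomials of $\cF$ take prescribed values at the three points.
There are at most $K^6|\cF|$ nonempty sets of polynomials of this form.
Adding them to the second application of Lemma \ref{le:thin}, with a larger $a$, excludes $K_{3,s_0}$.

\subsection{Proving Theorem \ref{th:Cubic}}

Let $k$ and $\Phi$ be as in Section \ref{sec:cubic}.
Since $k<\sqrt{12d}+1$, we can fix $\eps>0$ with $d-k+1-\eps=d-\sqrt{12d}$.
Let $K$ be a large integer.
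For $x,y\in[K]^d$ we have $\Phi(x+y)\in[CK^3]$, where $C$ is an integer that depends only on $\Phi$.
Given $z\in[CK^3]$ and $Y\subseteq\CC^d$, set
\[ V_z(Y)=\{x\in\CC^d:\ \Phi(x+y)=z \text{ for all } y\in Y\}. \]
Let $\cZ$ be the set of irreducible components of all the varieties $V_z(Y)$ and $V_z(V_z(Y))$, where $z\in[CK^3]$ and $Y\subseteq[K]^d$.
The variety $V_z(Y)$ depends only on the linear span of the cubics that define it, so it is defined by at most $\binom{d+3}{3}$ elements of $Y$.
By Theorem \ref{th:Bezout}(a), we have $|\cZ|\le K^{O(1)}$, and each member of $\cZ$ has degree at most $3^d$.
We apply Lemmas \ref{le:grid} and \ref{le:thin} with $L=K$ and $h=3^dK^{k-1}$.
This gives a constant $s_0$ and a set $X\subseteq[K]^d$ with
\[ |X|=\Theta\left(K^{d-\sqrt{12d}}\right), \]
such that every member of $\cZ$ of dimension below $k$ contains fewer than $s_0$ points of $X$.

By the pigeonhole principle, there is a $z$ such that at least $|X|^2/(CK^3)$ pairs $(x,y)\in X\times X$ satisfy $\Phi(x+y)=z$.
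We claim that the bipartite graph formed by these pairs has no $K_{s,s}$ for $s=3^ds_0$.
Suppose that $X_0,Y_0\subseteq X$ are the sides of such a subgraph.
Then $X_0\subseteq V_z(Y_0)$ and $Y_0\subseteq V_z(V_z(Y_0))$.
Hence $V_z(Y_0)$ has a component $A$, and $V_z(V_z(Y_0))$ has a component $A'$, each containing at least $s_0$ points of $X$.
Both components have dimension at least $k$, and $\Phi(x+y)=z$ on $A\times A'$.
This contradicts Lemma \ref{le:sums}.

Let $\pts=z^{-1/3}X$, and let $\vrts$ consist of the translates of $S=\{\Phi=1\}$ by the vectors of $-z^{-1/3}X$.
The incidence graph is the graph above, provided that these translates are distinct.
If two of them coincided, then $S$ would be invariant under a translation by some $v\ne 0$, and hence would be a union of lines parallel to $v$.
The quadratic form $\tau(x,x,v)$ would then vanish on $S$.
By homogeneity it would vanish on the open set $\{\Phi>0\}$, and hence everywhere.
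This would make $v$ a singular point of $\Phi$, which is impossible.

The configuration has density $\Omega(K^{-3})$.
Given $n$, choose $K=\Theta(n^{1/(d-\sqrt{12d})})$ with $|X|\ge n$ and pass to subsets. \qed

\section{Proof of Theorem \ref{th:Hyper}}\label{sec:upper}

We use the partition theorem in the following form.

\begin{theorem}\label{th:Partition} {\bf (Matou\v sek \cite{Mat92})}
For every $e\ge 2$ there is a constant $C_e$ with the following property.
Let $\cT$ be a finite set of hyperplanes in $\RR^e$, and let $2\le g<|\cT|$ be an integer.
Then $\cT$ can be split into groups of size between $g$ and $2g$ so that, for every point $p$, at most $C_e(|\cT|/g)^{1-1/e}$ groups contain both a hyperplane through $p$ and a hyperplane that misses $p$.
\end{theorem}

This is the dual of the usual statement about simplicial partitions.
Indeed, if a hyperplane contains some but not all of the points of a class, then it crosses the simplex of that class.

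Fix $N>1$, let $n$ be large, and set $T=n^{1/N}$.
Let $\Pi$ be a set of $n$ hyperplanes in $\RR^d$.
Let $\pts$ be a finite set of points, each lying on at least $n/T$ hyperplanes of $\Pi$, with no $K_{s,s}$ in the incidence graph.
For $0\le e\le d$, let $R_e$ be the maximum of $s$ and the largest number of points of $\pts$ on an $e$-dimensional flat.
In particular, $R_0=s$.
Finally, set
\[ \phi(e)=\max\left\{0,\frac{e-N}{e-1}\right\}. \]

\begin{lemma}\label{le:descent}
For $2\le e\le d$ and $1\le j\le e$, we have $R_e=O\left(T^{1+j\phi(e)}R_{e-j}\right)$.
\end{lemma}

\subsection{Proving Lemma \ref{le:descent}}

Let $E$ be an $e$-dimensional flat, and set $Q=\pts\cap E$.
We may assume that $|Q|\ge 4sT$, since otherwise $|Q|$ satisfies the required bound.
As $n$ is large, we also have $n/T\ge 4s^2$.

There are at least $|Q|n/T$ incidences between $Q$ and $\Pi$.
Fewer than $s$ hyperplanes contain $E$, and they contribute at most $s|Q|\le |Q|n/(4T)$ incidences.
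The hyperplanes with fewer than $s$ points of $Q$ contribute at most $sn\le |Q|n/(4T)$.
Each remaining hyperplane meets $E$ in a flat of dimension $e-1$, which we call its \emph{trace}.
A trace contains at least $s$ points, so it comes from fewer than $s$ hyperplanes.
Thus the set $\cT$ of distinct traces satisfies
\begin{equation}\label{eq:traces}
|\cT|\le n \qquad\text{and}\qquad I(Q,\cT)\ge\frac{|Q|n}{2sT}.
\end{equation}

Set $g=\lceil AT^{\phi(e)}\rceil$, where $A\ge\max\{s,2\}$ is a constant with $A^{1-1/e}\ge 4s^2C_e$.
Then $g^{1-1/e}\ge 4s^2C_eT^{(e-N)/e}=4s^2C_eTn^{-1/e}$, or equivalently
\begin{equation}\label{eq:g}
C_e(n/g)^{1-1/e}\le\frac{n}{4s^2T}.
\end{equation}
Split $\cT$ into groups by applying Theorem \ref{th:Partition} inside $E$.
If $|\cT|\le g$, use a single group instead.
Call a point of $Q$ \emph{heavy} for a group if it lies on at least $s$ members of that group.

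Fix $p\in Q$, and consider the groups that have a member through $p$ but for which $p$ is not heavy.
There are at most $n/(4s^2T)$ such groups.
This is clear when there is a single group.
Otherwise every group has at least $g\ge s$ members, so each such group also has a member that misses $p$, and we may use Theorem \ref{th:Partition} and \eqref{eq:g}.
These groups account for at most $n/(4sT)$ incidences of $p$.
By \eqref{eq:traces}, at least $|Q|n/(4sT)$ incidences involve a point and a member of a group for which that point is heavy.
The groups have at most $n$ members in total.
Hence some group $\cG$ has at least $|Q|/(4sT)$ heavy points.

We now cover the heavy points of $\cG$ with flats.
Let $p$ be such a point.
Starting from $E$, intersect with members of $\cG$ through $p$, one at a time, each time lowering the dimension by one.
Stop after $j$ steps, or earlier if no further step is possible.
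We obtain a flat $E'$ through $p$ that is the intersection of between $1$ and $j$ members of $\cG$.
If we made $j$ steps, then $\dim E'=e-j$.
If we stopped earlier, then $E'$ lies in every member of $\cG$ through $p$.
It then lies in at least $s$ hyperplanes of $\Pi$, so it contains fewer than $s$ points of $\pts$.
In both cases $|\pts\cap E'|\le R_{e-j}$.
There are at most $(2g)^j$ possibilities for $E'$, so
\[ \frac{|Q|}{4sT}\le(2g)^jR_{e-j}. \]
This proves the lemma. \qed

\subsection{Using Lemma \ref{le:descent}}

Let $N=d/\gamma+2\sqrt d+3$.
If $N\ge d$, then Theorem \ref{th:Hyper} follows from Theorem \ref{th:Upper}(a), so assume that $N<d$.
Suppose that $n$ is large, and that $n$ points and $n$ hyperplanes with no $K_{s,s}$ have at least $2n^2/T$ incidences, where $T=n^{1/N}$.
Let $\pts$ be the set of those points that lie on at least $n/T$ hyperplanes.
The other points account for at most $n^2/T$ incidences, so
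\begin{equation}\label{eq:many}
|\pts|\ge n/T=T^{N-1}.
\end{equation}

Set $j=\lceil\sqrt d\rceil$ and $e_i=d-ij$, and let $q$ be the first index with $e_q\le N$.
Then $e_q>N-j\ge 2$ and $q\le\sqrt d$.
Apply Lemma \ref{le:descent} with step $j$ to each of $e_0,\ldots,e_{q-1}$.
Then apply it to $e_q$ with step $e_q$.
Since $\phi(e_q)=0$, this last application gives $R_{e_q}=O(T)$.
Altogether,
\[ |\pts|\le R_d=O(T^\theta), \qquad\text{where}\quad \theta=q+1+j\sum_{i=0}^{q-1}\phi(e_i). \]
On $[N,d]$ the function $\phi$ is increasing and at most $1$.
Thus $j\phi(e_0)\le\sqrt d+1$, and $j\phi(e_i)\le\int_{e_i}^{e_{i-1}}\phi$ for $1\le i<q$.
Writing $u=N-1$, we get
\[ \theta\le 2\sqrt d+2+\int_N^d\frac{t-N}{t-1}\,dt=2\sqrt d+2+u-H(u), \]
where
\[ H(u)=2u+u\ln\frac{d-1}{u}-(d-1). \]
The equation $\gamma-\ln\gamma=2$ says that $H((d-1)/\gamma)=0$.
On $(0,d-1]$ we have $H'(t)=1+\ln((d-1)/t)\ge 1$.
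Therefore
\[ H(u)\ge u-\frac{d-1}{\gamma}=2\sqrt d+2+\frac1\gamma, \]
and so $\theta\le N-1-1/\gamma$.
For large $n$ this contradicts \eqref{eq:many}.
Hence the number of incidences is less than $2n^{2-1/N}$ for all large $n$. \qed

\section{Where curvature stops helping}\label{sec:limits}

We close with two limits on what curved hypersurfaces can achieve.

\parag{Grid constructions.}
Divide the first $d-1$ coordinates in Section \ref{ssec:general} by $K$ and the last one by $L$.
The configuration then satisfies the hypotheses of the next lemma with $\delta=1/L$, and has density $\Theta(\delta)$.
The proof is a covering by the thin boxes that are familiar from Knapp's example in harmonic analysis.

\begin{lemma}\label{le:barrier}
Let $0<\delta<1$, and let $\pts\subset[0,1]^{d-1}\times\delta\ZZ$ be a set of $m$ points.
Let $\vrts$ be the set of graphs of $n$ functions on $[0,1]^{d-1}$ whose first and second partial derivatives are continuous and bounded by a constant.
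Assume that $f(x)\in\delta\ZZ$ for each of these functions $f$ and each $(x,y)\in\pts$.
If the incidence graph has no $K_{s,s}$, then
\[ I(\pts,\vrts)=O\left((m+n)\delta^{-(d-1)/2}\right). \]
In particular, if $m=n$ and the density is $O(\delta)$, then $I(\pts,\vrts)=O\left(n^{2-2/(d+1)}\right)$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a small constant, and partition $[0,1]^{d-1}$ into $O(\delta^{-(d-1)/2})$ cubes of side at most $\sigma\sqrt\delta$.
For a function $f$ and a cube $Q$ with center $z$, define a \emph{label} of $f$ that consists of $Q$, the integer $\lfloor f(z)/(\sigma\delta)\rfloor$, and the integers $\lfloor\partial_if(z)/\sqrt\delta\rfloor$.
By Taylor's formula, two functions with a common label differ on $Q$ by $O(\sigma\delta)$, which is less than $\delta$.
They therefore agree at $x$ whenever $(x,y)\in\pts$ and $x\in Q$.

For each label, take the functions with that label and the points above $Q$ on their graphs.
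These form a complete bipartite subgraph, so its number of edges is at most $s$ times its number of vertices.
These subgraphs cover all the incidences.
Each function appears in $O(\delta^{-(d-1)/2})$ of them, and so does each point $(x,y)$.
Indeed, the point determines $Q$, and there are $O(\delta^{-(d-1)/2})$ choices for the rounded derivatives.
These in turn determine $f(z)=y+\nabla f(z)\cdot(z-x)+O(\delta)$ up to $O(\delta)$.
This proves the first bound.

For the second, combine the first bound and the bound $O(\delta n^2)$, with weights $2/(d+1)$ and $(d-1)/(d+1)$ in a geometric mean.
\end{proof}

Thus the leading constant $2$ in Theorem \ref{th:Parab} is optimal among such constructions, whatever the degree.

\parag{Graphs with no $K_{2,2}$.}
For $m$ points and $n$ hypersurfaces of bounded degree with no $K_{2,t}$, the upper bound of \cite{FPSSZ} is
\[ O\left(m^{(2d-2)/(2d-1)+\eps}n^{d/(2d-1)}+m+n\right). \]
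Sheffer \cite{Sh16}, and then Do and Sheffer \cite{DS}, showed that hyperplanes nearly attain it when $t$ is a large constant.
Choosing the normals by a congruence, in the spirit of \cite{BHPT}, shows that $t=2$ suffices when $m\le n$.

\begin{lemma}
For $d\ge 2$ and $m\le n\le m^2$, some $m$ points and $n$ hyperplanes in $\RR^d$ have no $K_{2,2}$ and $\Omega\left(m^{(2d-2)/(2d-1)}n^{d/(2d-1)}\right)$ incidences.
\end{lemma}
\begin{proof}
Set $K=\lceil(m^2/n)^{1/(2d-1)}\rceil$ and $p_0=(n^d/m)^{1/(2d-1)}$.
Since $m\le n\le m^2$, we have $K^{d-1}=O(p_0)$.
So there is a prime $p\ge\max\{p_0,K^{d-1}\}$ with $p=O(p_0)$.
For $0\le t<p$, let $a(t)\in\{0,\ldots,p-1\}^{d-1}$ be the reduction of $(t,tK,\ldots,tK^{d-2})$ modulo $p$.
Take the points $(x,y)\in\{0,\ldots,K-1\}^{d-1}\times\{0,\ldots,dKp-1\}$, and the hyperplanes $y=a(t)\cdot x+b$ with integer $0\le b<Kp$.
There are $dK^dp\ge m$ points and $Kp^2\ge n$ hyperplanes.
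Each hyperplane contains $K^{d-1}$ of the points, so the density is $1/(dKp)$.
Passing to subsets leaves at least $mn/(dKp)$ incidences, which is the asserted bound.

Two hyperplanes with the same $t$ are parallel.
If $t\ne t'$, then a common point of the hyperplanes $(t,b)$ and $(t',b')$ satisfies
\[ (t-t')(x_1+x_2K+\cdots+x_{d-1}K^{d-2})\equiv b'-b\pmod p. \]
The second factor on the left lies in $[0,p)$, and its digits in base $K$ are the coordinates of $x$.
The congruence therefore determines $x$, so the two hyperplanes share at most one of the points.
\end{proof}

\end{document}
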